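# Absolutely convergent Fourier series and metallic states in one-dimensional quasiperiodic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that absolute convergence of the Fourier series decides whether a typical weak quasiperiodic potential has a band of Bloch states. For regularly decaying amplitudes with random signs and almost every frequency, the band is present at weak coupling if the amplitudes are summable, and absent at every coupling if they are not. Amplitudes $\pm1/(k\log^\gamma k)$ are metallic exactly when $\gamma>1$, and $\gamma>2$ suffices for arbitrary signs. We also find the measure of the metallic band to first order in the coupling. The results hold for any number of frequencies.

---

In one dimension (1d) uncorrelated disorder localizes every state, whereas Bloch waves survive in a weak analytic quasiperiodic potential [1]. How rough can the potential be before they disappear? García-García and Cuevas [2] proposed differentiability as the control parameter. They predicted a metallic band for Fourier amplitudes $O(k^{-1-\beta})$ with any $\beta>0$. Their argument passes to the dual chain with long range hopping and treats its cosine potential as random, so it is heuristic.

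We begin with what is known. A generic continuous potential has no absolutely continuous spectrum [3]. Weak potentials with many derivatives have purely absolutely continuous spectrum [4]. Bloch waves have been constructed with more than $14\tau+2$ derivatives, where $\tau$ is the Diophantine exponent [5]. Two recent works come closer to the problem of Ref. [2]:

a) Wang and You [6] obtain purely absolutely continuous spectrum for Weierstrass potentials and some non Hölder ones. Their hypothesis forces the amplitudes, sorted by size, to decay faster than every power.

b) Cao, Shi and Wang [7] prove localization for hopping $|k|^{-r}$ with $r>\tau$. They require a monotone potential, which excludes the cosine.

For the cosine, perturbative and numerical studies point to $1/k$ as the critical decay [8]. This agrees with the resonance counting of Anderson and Levitov [9].

Here we prove the prediction of Ref. [2] for almost every frequency and go beyond power laws. We obtain a convergence criterion that is both necessary and sufficient, together with the size of the band.

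*Results.—* Write $e(t)=e^{2\pi it}$ and $e_k(x)=e(k\cdot x)$. Let $|k|$ be the maximum norm on $\mathbb Z^d$ and $\|t\|$ the distance from $t$ to $\mathbb Z$. We study

$$
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\epsilon V(x+n\omega)\psi_n,\qquad V=\sum_{k\ne0}\xi_ka_ke_k. \tag{1}
$$

Here $x,\omega\in\mathbb T^d$, $\epsilon>0$, $a_{-k}=\bar a_k$, $\sum|a_k|^2<\infty$ and $\xi_k=\xi_{-k}=\pm1$. *Random signs* are fair and, apart from this symmetry, independent. Put

$$
\|V\|_A=\sum_k|a_k|,\qquad w_j=2^{jd}\max_{2^{j-1}<|k|\le2^j}|a_k|.
$$

A Bloch wave is a solution $\psi_n=e(n\theta)f(x+n\omega)$ with $0\ne f\in L^2(\mathbb T^d)$. Equivalently, $f$ is an eigenvector of

$$
K_\theta f=e(\theta)f(\cdot+\omega)+e(-\theta)f(\cdot-\omega)+\epsilon Vf.
$$

In Fourier space this is the dual chain of Ref. [2]. Let $\mathcal B$ be the set of all energies of Bloch waves. We speak of a *metallic band* if its Lebesgue measure $|\mathcal B|$ is positive. The spectrum of $H$ is $\sigma$, and its absolutely continuous part is $\sigma_{ac}$.

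**Theorem.** Fix the amplitudes $a_k$. The following hold for almost every $\omega$.

a) If the signs are random and $\sum_{j\ge2}(w_j+w_j^2\,j\log j)<\infty$, then $|\mathcal B|$, $|\sigma_{ac}|$ and $|\sigma|$ all equal

$$
4-2\epsilon\|V\|_A+o(\epsilon),\qquad\epsilon\to0, \tag{2}
$$

where the error is $o(\epsilon)$ in mean absolute value.

b) If $\sum_jjw_j<\infty$, then Eq. (2) holds for every choice of signs.

c) Let the signs be random and $|a_k|\ge b(|k|)$, with $b$ nonincreasing and $\sum_kb(|k|)=\infty$. Then, for each $\epsilon>0$, almost surely $|\mathcal B|=0$.

d) If $V$ is continuous and $\|V\|_A=\infty$, then $(4-|\sigma|)/\epsilon\to+\infty$ as $\epsilon\to0$.

For $d=1$ all four statements also hold for every badly approximable $\omega$, such as the golden mean.

**Corollary.** Let $|a_k|\asymp b(|k|)$, with $b$ nonincreasing and $r^db(r)\log r$ eventually monotone. Take random signs and almost any $\omega$. If $\sum|a_k|<\infty$, there is a metallic band with probability $1-o(\epsilon)$. If $\sum|a_k|=\infty$, that probability is zero at every coupling.

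Indeed, in the convergent case $j2^{jd}b(2^j)$ must eventually decrease. Comparison with $\sum1/j$ then gives $w_j=O(1/(j\log j))$, so a) applies. The divergent case is c).

We use three standard facts about continuous $V$.

(i) For every $x$, $\sigma_{ac}$ is the essential closure of the zero set of the Lyapunov exponent [10]. A Bloch wave grows at most linearly for almost every $x$, so it forces this exponent to vanish. Hence $|\mathcal B|\le|\sigma_{ac}|\le|\sigma|$.

(ii) The rotation number $\rho$ is continuous in the transfer matrix, in the uniform norm, and is invariant under conjugations homotopic to the identity. The integrated density of states is $1-2\rho(E)$ [11].

(iii) If the transfer matrices grow exponentially, uniformly in $x$, then $E\notin\sigma$ [12].

Constants $C$ never depend on $\epsilon$, $\theta$, the signs or the running scale.

*Non summable potentials.—* We first prove c), with $\epsilon$ fixed. Approximate symmetries are a familiar obstruction to eigenvectors [13]. We combine one with the reversal of a single sign.

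By the Khintchine–Groshev theorem [14], for almost every $\omega$ and every $\delta>0$ the inequality $\|k\cdot\omega\|<\delta b(|k|)$ has infinitely many solutions. Fix a sequence $|k|\to\infty$ along which $\|k\cdot\omega\|=o(|a_k|)$.

Fix $\theta$ and suppose that $K_\theta$ has an eigenvector with positive probability. The set of triples $(\xi,E,f)$ with $K_\theta f=Ef$ and $\|f\|_2=1$ is closed. The measurable selection theorem therefore gives a measurable choice $f(\xi)$. Set $f=0$ when there is no eigenvector.

Let $f',E'$ be the choice after $\xi_{\pm k}$ is reversed. Since $f(\xi)$ can be approximated in mean square by functions of finitely many signs, $\mathbb E\|f'-f\|_2^2\to0$. Along a subsequence, $f'\to f$ almost surely. Take a configuration with this property and $f\ne0$.

The reversal adds $W=-2\epsilon\xi_k(a_ke_k+\bar a_ke_{-k})$ to $K_\theta$. From $(E'-E)\langle f,f'\rangle=\langle f,Wf'\rangle$ we get $E'-E=O(|a_k|)$. Since $\|(K_\theta-E)e_kf\|_2\le4\pi\|k\cdot\omega\|$,

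$$
(E'-E)\langle e_kf,f'\rangle=\langle e_kf,Wf'\rangle+o(|a_k|). \tag{3}
$$

By the Riemann–Lebesgue lemma the left side is $o(|a_k|)$, while the right side is $-2\epsilon\xi_ka_k(1+o(1))$. This is a contradiction.

For $d=1$ and badly approximable $\omega$, choose $l$ such that $\int e_{-l}f^2\ne0$ with positive probability. Kurzweil's theorem [15] gives, for almost every $\theta$ and all $l$, a sequence with $\|2\theta+(k+l)\omega\|=o(b(k))$. The same argument then works with $e_{k+l}\bar f$ in place of $e_kf$.

By Fubini's theorem, almost surely only a null set of $\theta$ carries eigenvectors. Cover the unit sphere of $L^2$ by countably many balls of radius $1/4$. Eigenvectors of $K_\theta$ and $K_{\theta'}$ in the same ball satisfy $|E-E'|\le2\|K_\theta-K_{\theta'}\|\le8\pi|\theta-\theta'|$. Thus $\mathcal B$ is a countable union of Lipschitz images of null sets. This proves c).

*Small denominators.—* We now prepare for a) and b). Replace $w_j$ by $\sum_{i\le j}2^{i-j}(w_i+(i+1)^{-3})$. This preserves either hypothesis and ensures $w_{j+1}\ge w_j/2$ and $w_j\ge(j+1)^{-3}$. Put $b_j=2^{-jd}w_j$ and

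$$
t_j=\max_{0<|k|\le2^j}\frac1{\|k\cdot\omega\|},\quad s_j=\sum_{0<|k|\le2^j}\frac1{\|k\cdot\omega\|},\quad u_j=\max_{|k|\le2^j}\frac1{\|2\theta+k\cdot\omega\|}.
$$

With $\varrho=2^{-2d-3}$ define

$$
T_j=\sum_{i\ge j}\varrho^{i-j}(t_i+u_i),\qquad S_j=\sum_{i\ge j}\varrho^{i-j}(s_i+u_i).
$$

The pigeonhole principle gives $2^{jd}\le T_j\le S_j$. Consecutive terms of either sequence are comparable. Set

$$
\Delta_J=\sum_{j>J}b_j^2T_jS_j\ \text{ in case a)},\qquad\Delta_J=\Big(\sum_{j>J}b_jS_j\Big)^2\ \text{ in case b)}.
$$

For $0<\theta<1/2$ let $v=\sin2\pi\theta$ and $\kappa=\epsilon/(2v)$. Lost energies will be measured by the subadditive functional

$$
\mathcal I[g]=\limsup_{\epsilon\to0}\frac1\epsilon\int_0^{1/2}v\min(1,\kappa^2g)\,d\theta.
$$

**Lemma 1.** For almost every $\omega$, and for every badly approximable $\omega$, $\mathcal I[\Delta_J]\to0$ as $J\to\infty$. Moreover $\mathcal I[\delta^2S_J^2]\le C_J\delta$ for all $\delta>0$.

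*Proof.* We first show that

$$
\sum_jb_j^2s_j(t_j+2^{jd}\log j)<\infty\ \text{ in case a)},\qquad\sum_jb_js_j<\infty\ \text{ in case b)}. \tag{4}
$$

For badly approximable $\omega$ this follows from $t_j\le C2^{jd}$ and $s_j\le Cj2^{jd}$.

In general, the set $\{t_j>1/b_j\}$ has measure at most $Cw_j$. By the Borel–Cantelli lemma it suffices to integrate the $j$th term over the complement and sum. In case b) this integral is at most $Cjw_j$.

In case a) let $N=2^j$. Call $k$ reduced if its components and the integer nearest to $k\cdot\omega$ have no common factor. For $0<|k|\le N$ let $X_k=\|k\cdot\omega\|^{-1}$ if $k$ is reduced and this number is at most $1/b_j$. Otherwise let $X_k=0$. On $\{t_j\le1/b_j\}$,

$$
t_j\le N^d+\sum_kX_k\mathbf 1_{X_k>N^d},\qquad s_j\le\sum_k\Big(1+\log\frac N{|k|}\Big)X_k.
$$

The weights in the last sum add up to $O(N^d)$.

For $k'\ne\pm k$, the set $\{X_k>y,\,X_{k'}>y'\}$ has measure at most $8/(yy')$. For nonparallel vectors this follows from the independence of $k\cdot\omega$ and $k'\cdot\omega$ modulo 1. For multiples $nk_0,n'k_0$ of a primitive vector it is the Duffin–Schaeffer count [16]. Namely, reduced fractions with denominators $n\ne n'$ are distinct, and at most $2\delta nn'$ pairs of them lie within distance $\delta$. Apply this to the intervals of radii $1/(ny)$ and $1/(n'y')$ around them.

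Integrating the tails gives

$$
\int X_k\le Cj,\qquad\int X_k^2\le C/b_j,\qquad\int X_k\mathbf 1_{X_k>N^d}X_{k'}\le Cj\log j.
$$

The $j$th term of Eq. (4) therefore has integral at most $C(w_j+w_j^2j\log j)$. This proves Eq. (4).

Next, uniformly in $z_0$,

$$
\int_0^1\|z\|\min\Big(1,\frac{a^2}{\|z\|^2\|z-z_0\|^2}\Big)dz\le Ca.
$$

Where $\|z-z_0\|\ge\|z\|/2$, bound the fraction by $4a^2/\|z\|^4$. Elsewhere use $\|z\|\asymp\|z_0\|$. Summing over $k$ and $j$ yields, for any $c_j\ge0$,

$$
\mathcal I\Big[\sum_jc_j^2u_j^2\Big]\le C\sum_j2^{jd}c_j. \tag{5}
$$

The region $v<\epsilon^{2/3}$ contributes $O(\epsilon^{4/3})$ to the integral defining $\mathcal I$. Outside it $v\kappa^2\le\epsilon^{4/3}$. In particular $\mathcal I$ vanishes on constants. Since $S_J^2\le C_J+C\sum_{i\ge J}\varrho^{i-J}u_i^2$, the second assertion follows.

In case b), the bound $b_j\le2^{d+1}b_{j+1}$ and the Cauchy–Schwarz inequality give $\Delta_J\le C+C\sum_{j>J}j^2b_j^2u_j^2$. Hence $\mathcal I[\Delta_J]\le C\sum_{j>J}jw_j$.

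In case a), the same bound and the monotonicity of $t_j,s_j,u_j$ give

$$
\Delta_J\le C\sum_{j>J}b_j^2(t_js_j+u_js_j+u_j^2).
$$

The first sum is a finite constant and the third is covered by Eq. (5). So is the set where some $\kappa b_ju_j>1$. On the remaining set $u_j\le2/(\epsilon b_j)$, so $\int u_j\,d\theta\le C2^{jd}\log((j+1)/\epsilon)$. By Eq. (4) the middle sum then contributes $O(\epsilon^{4/3}\log(1/\epsilon))$ to the integral. Thus $\mathcal I[\Delta_J]\le C\sum_{j>J}w_j$. ∎

*Summable potentials.—* We construct Bloch waves by adding one octave of $V$ at a time and adjusting the energy at fixed $\theta$. Analytic approximation and counterterms are due to Moser [17], and the gain from random signs is in the spirit of random data theory [18]. What allows us to reach the endpoint is to remove each octave in order of decreasing denominator, and to add the octaves as a martingale.

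Write $E=2\cos2\pi\theta+\epsilon\zeta$. In the basis $(1,e(-\theta))^T$, $(1,e(\theta))^T$ the transfer matrix is $R[I+\kappa(V-\zeta)\Gamma_0]\in SU(1,1)$, where

$$
R=\begin{pmatrix}e(\theta)&0\\0&e(-\theta)\end{pmatrix},\qquad\Gamma_0=i\begin{pmatrix}1&1\\-1&-1\end{pmatrix},\qquad\Gamma_0^2=0.
$$

Let $V_j$ contain the modes $2^{j-1}<|k|\le2^j$, and let $V_{\le j}=\sum_{i\le j}V_i$. A *solution at level $j$* consists of a real $\zeta_j$ and a map $P_j:\mathbb T^d\to SU(1,1)$. The map must be homotopic to $I$, holomorphic for $|{\rm Im}\,x|<2^{-j}$ and continuous up to the boundary. Its error $F_j$ is defined by

$$
P_j(x+\omega)^{-1}R\,[I+\kappa(V_{\le j}(x)-\zeta_j)\Gamma_0]\,P_j(x)=R\,[I+F_j(x)]. \tag{6}
$$

Matrices carry the Hilbert–Schmidt norm. Let $\|F\|_{p,h}$ be the normalized $L^p$ norm on the union of the tori ${\rm Im}\,x\in\{\pm h\}^d$. It is nondecreasing in $h$, by convexity. Let $\|F\|_{A,h}$ and $\|F\|_{*,h}$ be the sum and the supremum of $|\hat F(k)|e^{2\pi h|k|_1}$. The first is an algebra norm, and $\|FG\|_*\le\|F\|_*\|G\|_A$.

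Define $\tilde Y=R^{-1}Y(\cdot+\omega)R$ and $\mathcal LY=\tilde Y-Y$. The operator $\mathcal L$ multiplies each Fourier mode of each entry by a number of size comparable to its *denominator* $\eta$. On the diagonal $\eta=\|k\cdot\omega\|$, and off it $\eta=\|k\cdot\omega\pm2\theta\|$. Over the modes with $\eta\ne0$,

$$
\sum_{|k|\le2^i}\eta^{-1}\le C(s_{i+1}+u_i),\qquad\sum_{|k|\le2^i}\eta^{-2}\le C(t_{i+1}+u_i)^2. \tag{7}
$$

For the first bound, subtract the most resonant $k$ from the others. The second is Rüssmann's observation [19]: the points $k\cdot\omega$ are $1/t_{i+1}$ apart.

If $\mathcal LY=G$, replacing $P$ by $Pe^Y$ changes the error $F$ into

$$
e^{-\tilde Y}Fe^Y-\int_0^1e^{-t\tilde Y}Ge^{tY}dt=F-G+O\big((|Y|+|\tilde Y|)(|F|+|G|)\big). \tag{8}
$$

The estimate is pointwise, for bounded $Y$. It also holds with $Y$ in the $A$ norm and $F,G$ in the $*$ or $A$ norm.

In case b) the signs are fixed, and probabilities below refer to a one point space.

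**Lemma 2.** Take a solution at level $J$ depending only on the signs with $|k|\le2^J$. Suppose that $\|P_J\|_{A,2^{-J}}\le M$ and $S_J\|F_J\|_{A,2^{-J}}\le r_*$, with $M,r_*$ nonrandom. Put $\Xi=r_*^2+\kappa^2\Delta_J$. There is an event $\mathcal G$ on which Eq. (6) holds for the full potential with zero error, for some $P\in L^2$ and some energy with $\rho(E)=\theta$. Moreover

$$
\mathbb P(\mathcal G^c)+\mathbb E\big[\|P-P_J\|_2^2\,\mathbf 1_{\mathcal G}\big]\le C(M,d)\,\Xi. \tag{9}
$$

*Proof.* We may assume that $\Xi$ is small, since otherwise $\mathcal G=\emptyset$ will do. Consider the step from level $j-1$ to level $j$, and write $P,F$ for the old data. Let $N=2^j$ and $h=1/N$. Assume $\|P\|_{8,2h}\le M+1$ in case a) and $\|P\|_{A,2h}\le M+1$ in case b).

The matrix $\Gamma=P^{-1}\Gamma_0P$ is quadratic in the entries of $P$. On the real torus $\Gamma_{11}=i|P_{11}+P_{21}|^2$, and $|P_{11}+P_{21}|\ge1/|P|$. Hence $|\int\Gamma_{11}|\ge(M+1)^{-2}$. Choose real $c,c'$ so that the diagonals of

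$$
G=(\kappa V_j-c)\Gamma,\qquad G'=F-\tfrac12({\rm tr}\,F)I-c'\Gamma
$$

have zero mean. Both matrices take values in $su(1,1)$.

Add $V_j$ to the potential and $(c+c')/\kappa$ to $\zeta$. Since $\Gamma_0^2=0$, this multiplies $I+F$ on the right by $I+G-c'\Gamma$. Since $\det(I+F)=1$, the error becomes

$$
G+G'+\mathcal E_0,\qquad\mathcal E_0=-\tfrac12(\det F)I+F(G-c'\Gamma). \tag{10}
$$

*Arbitrary signs.* Put $r_j=S_j\|F_j\|_{*,2^{-j}}$. We have $\|G+G'\|_{*,2h}\le C(\kappa b_j+\|F\|_{*,2h})$ and $\|F\|_{A,h}\le CN^d\|F\|_{*,2h}\le Cr_{j-1}$. Take $Y=\mathcal L^{-1}(G+G')$ and $P_j=Pe^Y$. Equations (7), (8) and (10) give

$$
\|Y\|_{A,h}\le C(r_{j-1}+\kappa b_jS_j),\qquad r_j\le C(r_{j-1}+\kappa b_jS_j)^2.
$$

For small $\Xi$, induction gives $r_j\le\frac12(r_{j-1}+\kappa b_jS_j)$. The $r_j$ and the norms of the $Y$ then sum to $O(\sqrt\Xi)$. So the bound on $P$ persists, $P_j$ converges uniformly, and Eq. (9) holds.

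*Random signs: linear estimates.* Condition on the earlier octaves. Let $\Pi$ be a bounded Fourier multiplier with symbol $\phi$, acting on one matrix entry. We claim that

$$
\big(\mathbb E\|\Pi G\|_{4,h}^4\big)^{1/4}\le C\kappa b_j\Big(\sum_k|\phi(k)|^2e^{-|k|/N}\Big)^{1/2}. \tag{11}
$$

We may suppose that $\phi$ is supported in one orthant. Choose $\tau'\in\{\pm2h\}^d$ with $-k\cdot\tau'=2h|k|_1$ there. For $\tau\in\{\pm h\}^d$ we have $\Pi G(\cdot+i\tau)=\Phi*G(\cdot+i\tau')$, where $|\hat\Phi(k)|\le|\phi(k)|e^{-2\pi h|k|_1}$.

Let $g$ be the relevant entry of $\Gamma(\cdot+i\tau')$, so that $\|g\|_4\le C$. The contribution of $V_j\Gamma$ at the point $x$ is

$$
\sum_l\xi_la_le^{-2\pi l\cdot\tau'}\int\Phi(x-x')g(x')e_l(x')\,dx',
$$

with $l$ in the $j$th octave. By Khintchine's inequality and Parseval's identity, its fourth moment is at most $Cb_j^4(|\Phi|^2*|g|^2)^2(x)$. By Young's inequality this integrates to at most $Cb_j^4\|\Phi\|_2^4\|g\|_4^4$. For the term $c\Gamma$, use $\mathbb Ec^4\le C(\kappa b_j)^4$, again by Khintchine's inequality, and $\|\Phi*g\|_\infty\le\|\Phi\|_2\|g\|_2$. This proves Eq. (11).

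For $m\ge1$ let $G_m$ contain the modes of $G$ with $2^{-m-1}<\eta\le2^{-m}$, and let $Y_m=\mathcal L^{-1}G_m$. These again take values in $su(1,1)$. With all norms at width $h$, define

$$
y_j=\sum_m\|Y_m\|_\infty,\qquad q_j=T_j\sum_m\|Y_m\|_4\big(\|G_m\|_4+\|G_{\ge m}\|_4\big).
$$

We show that

$$
\mathbb E(y_j^2+q_j)\le C\kappa^2b_j^2T_jS_j. \tag{12}
$$

For $q_j$, Eq. (11) gives the bound $C\kappa^2b_j^2T_j\sum_m2^m\sum_{0<\eta\le2^{-m}}e^{-|k|/N}$. The double sum is at most $CS_j$ by Eq. (7).

For $y_j$, split each entry of $Y_m$ into shells indexed by $i\ge j$. The first shell is $|k|\le2^j$, and the others are $2^{i-1}<|k|\le2^i$. Let $\Lambda$ be the set of modes in one piece, and let $\mu=2^{-m}(t_{i+2}+u_i)$. The piece is empty unless $\mu\ge1$.

The points $k\cdot\omega$ with $k\in\Lambda+\Lambda$ are $1/t_{i+2}$ apart and lie in an arc of length $2^{2-m}$. Thus $|\Lambda|\le|\Lambda+\Lambda|\le5\mu$. A polynomial $p$ with modes in $\Lambda$ obeys $\|p\|_\infty\le|\Lambda+\Lambda|^{1/4}\|p\|_4$, by the Cauchy–Schwarz inequality applied to $p^2$. By Eq. (11), the root mean square of the supremum of the piece is therefore at most

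$$
C\kappa b_j2^m\mu^{3/4}e^{-2^{i-j}/4}=C\kappa b_j(t_{i+2}+u_i)\,\mu^{-1/4}e^{-2^{i-j}/4}.
$$

The sum over $m$ is geometric. The sum over $i$ then gives $(\mathbb Ey_j^2)^{1/2}\le C\kappa b_jT_j$, which completes Eq. (12).

*Random signs: one step.* Now put $r_j=T_j\|F_j\|_{2,2^{-j}}$, and suppose that $r_{j-1},y_j\le1$. Let $Y'=\mathcal L^{-1}G'$. We have $\|G'\|_{2,2h}+|c'|\le Cr_{j-1}/T_j$. The Cauchy–Schwarz inequality for Fourier coefficients and Eq. (7) give, at width $h$,

$$
\|F\|_\infty+\|c'\Gamma\|_\infty+\|Y'\|_\infty\le Cr_{j-1}.
$$

Also $\|G\|_\infty\le2y_j$. Hence $T_j\|\mathcal E_0\|_2\le Cr_{j-1}(r_{j-1}+y_j)$.

Define $P_j=P\,(e^{Y_1}e^{Y_2}\cdots)\,e^{Y'}$. The product converges uniformly. After $m$ factors write the error as $G_{>m}+G'+\mathcal E_m$. By Eq. (8),

$$
\|\mathcal E_m-\mathcal E_{m-1}\|_2\le C\|Y_m\|_\infty\big(\|G'\|_2+\|\mathcal E_{m-1}\|_2\big)+C\|Y_m\|_4\big(\|G_m\|_4+\|G_{\ge m}\|_4\big).
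$$

The choice of $c$ ensures that $G_{>m}\to0$. Sum over $m$, and then remove $G'$ with the last factor. With $Y^{(j)}=\sum_mY_m$ we obtain

$$
r_j\le C\big[r_{j-1}(r_{j-1}+y_j)+q_j\big],\qquad P_j=P_{j-1}\big[I+Y^{(j)}+O(y_j^2+r_{j-1})\big]. \tag{13}
$$

The last remainder is uniform on the strip.

*Random signs: all steps.* Define

$$
Z_j=\sum_{J<i\le j}(y_i^2+q_i),\qquad\mathcal M_j=\sum_{J<i\le j}P_{i-1}Y^{(i)}.
$$

Stop at the first $j$ for which $Z_j>\delta_0$ or $\|\mathcal M_j\|_{8,2^{-j}}>1/2$. Here $\delta_0$ is small and depends only on $M$ and $d$. Before that time, Eq. (13) gives inductively $r_j\le r_{j-1}/2+Cq_j$ and

$$
\sum_{J\le i\le j}r_i+\|P_j-P_J-\mathcal M_j\|_{8,2^{-j}}\le C(r_*+Z_j)\le\tfrac12. \tag{14}
$$

So the assumed bound on $P$ persists.

Given the earlier octaves, $Y^{(j)}$ is linear in the new signs and hence symmetric. We use the two point inequality [20]

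$$
\tfrac12\big(\|U+W\|_8^2+\|U-W\|_8^2\big)\le\|U\|_8^2+7\|W\|_8^2,
$$

which follows from the pointwise bound $\frac12(|U+W|^8+|U-W|^8)\le(|U|^2+7|W|^2)^4$. With Eq. (12), it shows that the stopped values of $\|\mathcal M_j\|_{8,2^{-j}}^2$ and of $Z_j$ have expectations at most $C\kappa^2\Delta_J$.

Let $\mathcal G$ be the event that we never stop. Markov's inequality gives $\mathbb P(\mathcal G^c)\le C\Xi$. The stopped martingale converges almost surely in $L^2(\mathbb T^d)$, and on $\mathcal G$ the remainders in Eq. (13) are summable. Thus $P_j$ converges in $L^2$, and Eq. (14) gives Eq. (9).

*The limit.* In both cases $\sum_j(|c|+|c'|)<\infty$ almost surely on $\mathcal G$, so $\zeta_j$ converges. On the real torus $F_j\to0$ and $V_{\le j}\to V$ uniformly. We may pass to the limit in Eq. (6), and fact (ii) gives $\rho(E)=\theta$. ∎

*Size of the metallic band.—* We first express $|\mathcal B|$ through the solutions of Lemma 2. Let $(p_1,p_2)$ be the first column of $P$, and let $f=p_1+p_2$. Returning to the original basis gives

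$$
K_\theta f=Ef,\qquad f(x-\omega)=p_1(x)+e(2\theta)p_2(x).
$$

Integrating the second identity shows that $\int p_2=0$. Since $|p_1|^2-|p_2|^2=1$,

$$
\|f\|_2^2=1+2\|p_2\|_2^2+2\,{\rm Re}\int(p_1-1)\bar p_2\le1+C\|P-I\|_2^2. \tag{15}
$$

The same identities give ${\rm Im}\,[e(\theta)f(x)\overline{f(x-\omega)}]=v$. Therefore $\langle f,(\partial_\theta K_\theta)f\rangle=-4\pi v$.

Fix the signs. Since $\rho(E)=\theta$, the energy $E(\theta)$ agrees, outside a countable set, with the strictly decreasing inverse of $\rho$. That inverse is differentiable almost everywhere. The construction is measurable in $\theta$, so by Lusin's theorem almost every successful $\theta$ is a limit of successful $\theta'$ with $f_{\theta'}\to f_\theta$. The identity

$$
(E(\theta')-E(\theta))\langle f_\theta,f_{\theta'}\rangle=\langle f_\theta,(K_{\theta'}-K_\theta)f_{\theta'}\rangle
$$

then gives $dE/d\theta=-4\pi v/\|f\|_2^2$.

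Put $\nu=\|f\|_2^{-2}$ where the construction succeeds and $\nu=0$ elsewhere. Since $\int_0^{1/2}4\pi v\,d\theta=4$,

$$
4-|\mathcal B|\le\int_0^{1/2}4\pi v\,(1-\nu)\,d\theta. \tag{16}
$$

*A single resonance.* For $k\ne0$ let $\theta_k\in(0,1/2)$ solve $2\theta_k+k\cdot\omega\in\mathbb Z$. Introduce the detuning $z=4\pi\sin(2\pi\theta_k)(\theta-\theta_k)/\epsilon$.

Consider a fixed trigonometric polynomial potential with zero mean and $k$th coefficient $a$, and keep $z,\zeta$ bounded. As $\epsilon\to0$, the denominators of $(V-\zeta)\Gamma_0$ stay away from zero, except for the modes in

$$
Q=i\begin{pmatrix}-\zeta&\bar ae_{-k}\\-ae_k&\zeta\end{pmatrix}.
$$

One application of Eq. (8), with $Y=O(\epsilon)$, brings the transfer matrix to the form

$$
R\,[I+\kappa Q+O(\epsilon^2)]. \tag{17}
$$

*Upper bound.* At $z=0$ we have $\mathcal LQ=0$. A product of $n$ matrices (17) along the orbit of $x$ is therefore $R^n\prod[I+\kappa Q(x)+O(\epsilon^2)]$, with the same $Q(x)$ in every factor. The eigenvalues of $Q(x)$ are $\pm(|a|^2-\zeta^2)^{1/2}$.

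For $|\zeta|\le|a|-\delta$ and small $\epsilon$, all factors preserve and expand a cone around the unstable direction of $Q(x)$. By fact (iii), there is a gap of width at least $2\epsilon(|a|-\delta)$ around $2\cos2\pi\theta_k$.

For the band edges, solve $g(x+\omega)+g(x-\omega)-2g(x)=-V(x)$. The positive sequence $\psi_n=1+\epsilon g(x+n\omega)$ satisfies $H\psi\le(2+C\epsilon^2)\psi$ pointwise, so $H\le2+C\epsilon^2$. Conjugation by $(-1)^n$ treats the lower edge.

Now let $V$ be continuous. Approximate it uniformly within $\delta$ by a polynomial with zero mean. This moves the spectrum by at most $\epsilon\delta$ and each coefficient by at most $\delta$. Keep finitely many gaps, let $\epsilon\to0$ and then $\delta\to0$, and finally increase the number of gaps. The result is

$$
\liminf_{\epsilon\to0}\frac{4-|\sigma|}\epsilon\ge2\|V\|_A. \tag{18}
$$

This proves d). If $\|V\|_A<\infty$ we may approximate by partial sums, so the bound is uniform in the signs.

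*Lower bound away from resonances.* Fix $J$, and then a large $L$. Remove the windows $|z|\le L$ around the $\theta_k$ with $0<|k|\le2^J$. Remove also $\{v<\epsilon^{2/3}\}$, which costs $o(\epsilon)$ in Eq. (16).

On what remains take $\zeta_J=0$ and $P_J=e^Y$, with $Y=\mathcal L^{-1}(\kappa V_{\le J}\Gamma_0)$. For small $\epsilon$,

$$
\|Y\|_A\le C_J\min(1/L,\kappa S_J),\qquad\|F_J\|_A\le C_J\kappa/L.
$$

Lemma 2 applies with $M=2$ and $r_*=C_J\kappa S_J/L$. By Eq. (15),

$$
\mathbb E(1-\nu)\le C\min(1,\Xi)+C_JL^{-2}\min(1,\kappa^2L^2S_J^2),
$$

with $C$ independent of $J$. By Lemma 1 this region contributes at most $\epsilon\,(C\mathcal I[\Delta_J]+C_J/L+o(1))$ to the mean of Eq. (16).

*Lower bound in the windows.* The parts $|z|<1/L$ cost at most $C_J\epsilon/L$. For $1/L\le|z|\le L$, choose another level $J'>J$ and apply Eq. (17) to $V_{\le J'}$, with $a=\xi_ka_k$.

Take $\zeta=z-{\rm sgn}(z)\sqrt{z^2+|a|^2}$. This is an eigenvalue of $\begin{pmatrix}0&\bar a\\a&2z\end{pmatrix}$. Its eigenvector $(\alpha_1,\alpha_2)$ can be normalized by $|\alpha_1|^2-|\alpha_2|^2=1$, and then

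$$
\nu_*:=\frac1{|\alpha_1|^2+|\alpha_2|^2}=\frac{|z|}{\sqrt{z^2+|a|^2}}.
$$

Let $P_*\in SU(1,1)$ have first column $(\alpha_1,\alpha_2e_k)$. It is homotopic to $I$. Since $e(2\theta+k\cdot\omega)-1=2i\kappa z+O(\epsilon^2)$, the eigenvalue equation says that $\mathcal LP_*=\kappa QP_*+O(\epsilon^2)$. Thus $e^YP_*$ is a solution at level $J'$ with error $O(\epsilon^2)$.

For small $\epsilon$, Lemma 2 applies with $M$ independent of $J'$ and with $r_*=o(1)\,\kappa S_{J'}$. Since $\|f\|_2\ge1/(M+1)$ on $\mathcal G$, it gives

$$
\mathbb E|\nu-\nu_*|\le C_{J,L}\min(1,\Xi)^{1/2}+o(1).
$$

By the Cauchy–Schwarz inequality and Lemma 1, replacing $\nu$ by $\nu_*$ changes the mean of Eq. (16) by at most $\epsilon\,(C_{J,L}\mathcal I[\Delta_{J'}]^{1/2}+o(1))$.

In the window $4\pi v\,d\theta=\epsilon(1+o(1))\,dz$, and

$$
\int_{-\infty}^\infty\Big(1-\frac{|z|}{\sqrt{z^2+|a_k|^2}}\Big)dz=2|a_k|.
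$$

Let $\epsilon\to0$, $J'\to\infty$, $L\to\infty$ and $J\to\infty$, in this order. We obtain

$$
\limsup_{\epsilon\to0}\frac{4-\mathbb E|\mathcal B|}\epsilon\le2\|V\|_A.
$$

Together with the uniform bound (18) and $|\mathcal B|\le|\sigma_{ac}|\le|\sigma|$, this proves a) and b). ∎

*Examples and cold atoms.—* Take $d=1$. The potentials of Ref. [2] fall under b). For $V=\sum_{k\ge1}k^{-1-\beta}\cos2\pi kx$, the band loses $2\epsilon\sum_kk^{-1-\beta}$ to first order. The slope diverges like $2/\beta$ as $\beta\to0$, which quantifies the trend proposed there. For $V=2\cos2\pi x$, Eq. (2) agrees with the exact Aubry–André value $4-4\epsilon$ [21].

Smoothness and metallic behavior need not go together. The potential $\sum_{k\ge2}\cos(2\pi kx)/(k\log^3k)$ is metallic by b). It is not Hölder continuous of any order, because its Fejér means converge only logarithmically at $x=0$. In contrast, $\sum_{k\ge2}\pm\cos(2\pi kx)/(k\log k)$ is almost surely in $C^{1/2}$, by the Salem–Zygmund bound [22] on each octave. It has no metallic band at any coupling.

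The series $\sum\pm k^{-\beta-1/2}\cos2\pi kx$, with $\beta>0$, is a fractional integral of noise on the circle. By the Corollary it is metallic exactly when $\beta>1/2$. This is the threshold found numerically in Ref. [2] for a related finite size model. In our infinite chain the critical point is also decided, and it has no band.

In the metallic phase the group velocity has magnitude $2v\nu>0$. Every state with an absolutely continuous component has time averaged mean square displacement at least of order $t^2$ [23], so the motion is ballistic.

A multichromatic optical lattice with typical wavelengths, in its tight binding description, is covered by b). Weak modulations of amplitudes $A_i$ reduce the measure of the band by $2\sum A_i$ to first order, independently of those wavelengths.

In summary: a) for regular amplitudes and random signs, a band of Bloch states exists at weak coupling if and only if the Fourier series converges absolutely; b) for such amplitudes, $\sum|a_k|\log|k|<\infty$ suffices for all signs; c) the band has measure $4-2\epsilon\|V\|_A+o(\epsilon)$ and fills the spectrum up to measure $o(\epsilon)$. Two questions remain. In the divergent case we have not excluded absolutely continuous spectrum without Bloch waves. For amplitudes $1/(k\log^\gamma k)$ with $1<\gamma\le2$, we have not excluded exceptional choices of signs.

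---

[1] E. I. Dinaburg and Ya. G. Sinai, Funct. Anal. Appl. **9**, 279 (1975); L. H. Eliasson, Commun. Math. Phys. **146**, 447 (1992).

[2] A. M. García-García and E. Cuevas, arXiv:0808.3757.

[3] A. Avila and D. Damanik, Duke Math. J. **130**, 393 (2005).

[4] A. Cai, arXiv:2103.15525.

[5] A. Cai, H. Lv and Z. Wang, *Quantitative reducibility of $C^k$ quasi-periodic cocycles* (2025); see the account in A. Cai, Y. Gao and J. He, arXiv:2610.26977.

[6] X. Wang and J. You, arXiv:2609.11025.

[7] H. Cao, Y. Shi and P. Wang, arXiv:2611.17799.

[8] C. Monthus, arXiv:1706.04099; X. Deng *et al.*, arXiv:1808.03585.

[9] P. W. Anderson, Phys. Rev. **109**, 1492 (1958); L. S. Levitov, Phys. Rev. Lett. **64**, 547 (1990).

[10] This is the Ishii–Pastur–Kotani theorem; see B. Simon, Commun. Math. Phys. **89**, 227 (1983). For independence of $x$, see Y. Last and B. Simon, Invent. Math. **135**, 329 (1999).

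[11] M. Herman, Comment. Math. Helv. **58**, 453 (1983); F. Delyon and B. Souillard, Commun. Math. Phys. **89**, 415 (1983).

[12] R. Johnson, J. Differential Equations **61**, 54 (1986).

[13] S. Jitomirskaya and B. Simon, Commun. Math. Phys. **165**, 201 (1994).

[14] V. Beresnevich and S. Velani, Int. Math. Res. Not. **2010**, 69.

[15] J. Kurzweil, Studia Math. **15**, 84 (1955).

[16] R. J. Duffin and A. C. Schaeffer, Duke Math. J. **8**, 243 (1941).

[17] J. Moser, Ann. Scuola Norm. Sup. Pisa **20**, 499 (1966); Math. Ann. **169**, 136 (1967).

[18] J. Bourgain, Commun. Math. Phys. **176**, 421 (1996).

[19] H. Rüssmann, Lecture Notes in Physics **38**, 598 (1975).

[20] K. Ball, E. Carlen and E. H. Lieb, Invent. Math. **115**, 463 (1994).

[21] S. Jitomirskaya and I. Krasovsky, Math. Res. Lett. **9**, 413 (2002).

[22] J.-P. Kahane, *Some Random Series of Functions*, 2nd ed. (Cambridge University Press, 1985).

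[23] This is the Guarneri–Combes–Last bound; see Y. Last, J. Funct. Anal. **142**, 406 (1996).
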